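\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ou}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bI}{\mathbb I}
\newcommand{\Sp}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\trop}{\operatorname{trop}}
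\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\ch}{\widetilde{\operatorname{ch}}}
\newcommand{\RHom}{R\mathcal Hom}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\eps}{\varepsilon}

\title[Logarithmic orbifold DT theory]{Logarithmic Orbifold Donaldson--Thomas Theory and the General Degeneration Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct logarithmic Donaldson--Thomas theory for 3-dimensional projective Deligne--Mumford stacks. We then prove a degeneration formula for all simple normal crossings degenerations of such stacks, with any number of components and any multiplicities. It holds for virtual fundamental classes and for virtual structure sheaves. Its numerical version computes every descendent invariant of the smooth fiber, including those with insertions from the vanishing cohomology.
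\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The Donaldson--Thomas invariants of a smooth projective 3-fold are integrals over the virtual class of its Hilbert scheme of curves \cite{Th,MNOP}. One of the main ways to compute them is to degenerate the 3-fold. A degeneration is called simple if its central fiber is a transversal union $Y_-\cup_DY_+$ of two smooth pieces. In this case J.~Li and B.~Wu \cite{LW} expressed the invariants of the smooth fiber through the relative invariants of $(Y_\pm,D)$, and F.~Qu \cite{Qu} gave a K-theoretic version. Z.~Zhou \cite{Zh} extended the Li--Wu formula to orbifolds, that is, to smooth Deligne--Mumford stacks, and Y.~Lin \cite{Lin} did the same for stable pairs. For varieties, D.~Maulik and D.~Ranganathan \cite{MR1,MR2} built a logarithmic DT theory and proved a formula for simple normal crossings degenerations; see \cite{KHR} for the moduli spaces in higher dimension.

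Two restrictions remain. The first is that for orbifolds only simple degenerations are covered. A general family cannot be put in this form, since the monodromy $T$ of a simple degeneration satisfies $(T-1)^2=0$.

The second is that these formulas, also for varieties, need insertions which extend over the total space of the family. In \cite{Zh} the insertions are moreover disjoint from $D$. In Gromov--Witten theory, classes that do not extend were handled by Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ} for complete intersections, and by Maulik and Ranganathan \cite{MR3} in general, using monodromy and classes on fiber powers.

The purpose of this paper is to remove both restrictions. To our knowledge, the formula with arbitrary insertions and the K-theoretic formula for normal crossings degenerations are new for varieties as well.

Several ideas are taken from earlier work. Expansions along graphs, tube components and the choice of a cone structure on the space of graphs come from \cite{MR1}. Gluing along a modified diagonal comes from \cite{MR2}, and is close to Parker's formula \cite{Pa}. Limits are found by Tevelev's method \cite{Te}. Marked points were introduced into relative sheaf counting by Oberdieck \cite{Ob}, and our use of monodromy is a local form of the strategy of \cite{ABPZ,MR3}. Since we need stacks, marked points and multiplicities at the same time, we prove the foundational statements here rather than quote them.

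\subsection{Outline}

We work over $\C$. Chow groups and cohomology have complex coefficients, and K-theory means the Grothendieck group of coherent sheaves. A Deligne--Mumford stack, or a family of them, is \emph{projective} if it is a proper quotient stack whose coarse moduli space is projective over the base.

Let $C$ be a smooth affine curve with an \'etale function $t\colon C\to\A^1$ vanishing only at a point $0$. Throughout, $\pi\colon X\to C$ is a flat projective family of Deligne--Mumford stacks of relative dimension 3. We assume that $X$ is smooth, that $\pi$ is smooth away from $0$, and that
\[
X_0=m_1Y_1+\dots+m_nY_n,\qquad m_i\ge1,
\]
where the $Y_i$ are smooth divisors meeting transversally. By resolution of singularities, any flat projective family that is smooth away from $0$ takes this form after blowing up in the central fiber. There is no condition on the stabilizer groups.

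Fix a nonzero homomorphism $P\colon K^0(X)\to\Z$ and $r\geq0$. For $c\ne0$, let $\Hilb^P(X_c)$ parameterize the closed substacks $Z\subset X_c$ of dimension at most one with $\chi(Z,-)=P$. Let $IX_c$ be the inertia stack. We extend the spaces $\Hilb^P(X_c)\times(IX_c)^r$ to a proper Deligne--Mumford stack $\cM^P\to C$ with a virtual class. It depends on the choice of a finite complex of cones $\Sigma$, which parameterizes graphs.

A \emph{splitting datum} $(G,\theta)$ consists of
\begin{enumerate}[1)]
\item a graph $G$ with rational vertices and straight edges, embedded in the simplex $\{x\in\R^n_{\ge0}:\sum m_ix_i=1\}$, with marked vertices $x_1,\dots,x_r$;
\item homomorphisms $\theta_v,\theta_e\colon K^0(X)\to\Z$ for its vertices and edges, with $\sum\theta_v-\sum\theta_e=P$.
\end{enumerate}
Each vertex defines a logarithmic 3-orbifold $X_v$. If $X_0$ is reduced and $v$ has support $I$, the interior of $X_v$ is a $\Gm^{|I|-1}$-torsor over the open stratum of $\bigcap_{i\in I}Y_i$. Each edge defines a logarithmic orbifold surface.

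To a vertex we attach a proper DT moduli stack $\cM^v$. It has an evaluation map to a smooth proper stack $E^v$, which records the points on the adjacent surfaces and the marked points at $v$. There is a similar stack $E_{G,\theta}$ in which every edge occurs once, and a diagonal map $\delta\colon E_{G,\theta}\to\prod_vE^v$. Let $i_c\colon\{c\}\to C$ be the inclusion.

\begin{thm}[Degeneration formula -- cycle version]\label{thm:cycle}
For each splitting datum there is a proper Deligne--Mumford stack $\cM_{G,\theta}$ with a virtual class and with morphisms
\[
\cM^P_0\xleftarrow{\ \iota\ }\cM_{G,\theta}\xrightarrow{\ \nu\ }\Big(\prod_v\cM^v\Big)\times_{\prod_vE^v}E_{G,\theta},
\]
such that
\begin{align}
i_c^![\cM^P]^\vir&=[\Hilb^P(X_c)]^\vir\times[(IX_c)^r]\qquad(c\neq0),\label{eq:c}\\
i_0^![\cM^P]^\vir&=\sum_{G,\theta}\iota_*[\cM_{G,\theta}]^\vir,\label{eq:0}\\
\nu_*[\cM_{G,\theta}]^\vir&=\delta^!\prod_v[\cM^v]^\vir.\label{eq:nu}
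\end{align}
Only finitely many terms of \eqref{eq:0} are nonzero, and their graphs lie on rays of $\Sigma$.
\end{thm}

In K-theory all cones of $\Sigma$ contribute.

\begin{thm}[Degeneration formula -- K-theoretic version]\label{thm:K}
Formulas \eqref{eq:c} and \eqref{eq:nu} hold for virtual structure sheaves. For each nonzero cone $\sigma\in\Sigma$, let $G_\sigma$ be any rational graph in the simplex that lies in the interior of $\sigma$. Then
\[
i_0^!\,\Ou^\vir_{\cM^P}=\sum_{\sigma\ne0}(-1)^{\dim\sigma-1}\sum_\theta\iota_*\Ou^\vir_{\cM_{G_\sigma,\theta}}.
\]
\end{thm}

The stacks $\cM^v$ define logarithmic descendent invariants $\langle\prod\tau_{k_i}\mid\xi\rangle_{X_v}^\theta$ for $\xi\in H^*(E^v)$. Choose a basis $\{\xi^v_a\}$ of each $H^*(E^v)$.

\begin{thm}[Degeneration formula -- numerical version]\label{thm:num}
For arbitrary classes $\gamma_1,\dots,\gamma_r\in H^*(IX_c)$,
\[
\Big\langle\prod_{i=1}^r\tau_{k_i}(\gamma_i)\Big\rangle_{X_c}^P
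=\sum_{G,\theta}\ \sum_{\mathbf a=(a_v)}g_{G,\theta}^{\mathbf a}\prod_v\Big\langle\prod_{x_i=v}\tau_{k_i}\ \Big|\ \xi^v_{a_v}\Big\rangle_{X_v}^\theta .
\]
The inner sum vanishes for all but finitely many $(G,\theta)$. The coefficients are given by \eqref{eq:g}. They are computed from $\gamma_1\otimes\dots\otimes\gamma_r$ by ordinary cohomology and the limit mixed Hodge structure, without virtual classes.
\end{thm}

The class $P$ may combine several topological classes on $X_c$. The theorem determines the invariants of each of them separately (Corollary \ref{cor:classes}). We do not treat stable pairs, or smooth fibers that carry a boundary divisor.

Section \ref{sec:exp} constructs the stacks of expansions, and Section \ref{sec:adm} introduces admissible and stable substacks. Properness is proved in Section \ref{sec:proper}. Section \ref{sec:DT} defines the logarithmic invariants. Theorems \ref{thm:cycle} and \ref{thm:K} are proved in Section \ref{sec:cycle}, and Theorem \ref{thm:num} in Section \ref{sec:num}.

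\section{Stacks of expansions}\label{sec:exp}

In this section we describe the targets, their expansions, and the Artin stacks over which the expansions vary.

\subsection{Cones and targets}

A \emph{cone} $\sigma$ is a rational polyhedral cone spanning $\Lambda_\sigma\otimes\R$, for a given lattice $\Lambda_\sigma$. It may contain lines. Put
\[
U_\sigma=\Sp\C[\sigma^\vee\cap\Lambda_\sigma^\vee],\qquad T_\sigma=\Lambda_\sigma\otimes\Gm,\qquad\cA_\sigma=[U_\sigma/T_\sigma].
\]
A \emph{complex} $\Sigma$ is a finite set of cones glued along faces, and $\cA_\Sigma$ is glued from the $\cA_\sigma$. If $\Sigma$ is connected, the identity elements of the tori define a \emph{base point} of $\cA_\Sigma$. A \emph{refinement} $\Sigma'\to\Sigma$ is a bijection that maps each cone linearly and integrally into a cone; it may shrink the lattices. We use three standard facts of toric geometry.

\begin{enumerate}
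\item[(T1)] Let $R$ be a discrete valuation ring with fraction field $K$. The extensions to $R$ of the base point $\Sp K\to\cA_\Sigma$ have no automorphisms, and they correspond to the lattice points of $\Sigma$.
\item[(T2)] A refinement gives a proper morphism $p\colon\cA_{\Sigma'}\to\cA_\Sigma$ of Deligne--Mumford type with $Rp_*\Ou=\Ou$. If $\Sigma$ is strictly convex, then $\dim\cA_\Sigma=0$ and $p$ is birational. If the cones of $\Sigma$ contain a line, then $\dim\cA_\Sigma<0$.
\item[(T3)] Call $\Sigma\to\Xi$ \emph{weakly semistable} if $\Xi$ is smooth, $\Sigma$ is strictly convex, and each cone maps onto a cone, surjectively on lattices. Then $\cA_\Sigma\to\cA_\Xi$ is flat, and $\cA_\Sigma\times_{\cA_\Xi}\cA_{\Xi'}=\cA_{\Sigma\times_\Xi\Xi'}$ for every smooth complex $\Xi'$ over $\Xi$ \cite{AK,Mo}.
\end{enumerate}
Any map becomes weakly semistable after refinement. Indeed, make $\Sigma$ strictly convex, take a smooth refinement of $\Xi$ in which the image of each cone is a union of cones, and cut $\Sigma$ by preimages. Then replace the lattices of $\Xi$ by a sufficiently divisible multiple, and those of $\Sigma$ by the preimages.

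We treat two cases in parallel. In the \emph{logarithmic case} we put $\cB_\Sigma=\cA_\Sigma$. In the \emph{degeneration case} each complex carries an integral \emph{height} $h\colon\Sigma\to\R_{\ge0}$, maps preserve heights, and
\[
\cB_\Sigma=\cA_\Sigma\times_{[\A^1/\Gm]}C .
\]
If $h\neq0$ on $\sigma$, then $\cB_\sigma=[U_\sigma/\ker(T_\sigma\to\Gm)]\times_{\A^1}C$.

Let $s\in\Sigma$ be a rational point, of positive height in the degeneration case. The \emph{tangent complex} $\Sigma_s$ consists of the cones $\sigma+\R s$ for $\sigma\ni s$, intersected with $\ker h$ in the degeneration case. It always belongs to the logarithmic case. Sending a monomial $\chi^f$ to its restriction if $f(s)=0$, and to zero otherwise, defines a finite morphism
\[
\kappa_s\colon\cA_{\Sigma_s}\longrightarrow\cB_\Sigma
\]
onto the closure of the stratum of $s$. It is functorial for maps of complexes.

\begin{defn}
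In the logarithmic case, a \emph{target} is a projective Deligne--Mumford stack $W$ with a smooth morphism $W\to\cB_\Delta$ of relative dimension $d\in\{2,3\}$, where $\Delta$ is a cone. Its \emph{interior} $W^\circ$ is the fiber over the base point. In the degeneration case the target is $W=X$, with $d=3$, $\Delta=\R_{\geq0}^n$ and $h=\sum m_ix_i$; the map $X\to\cB_\Delta$ is given by $\pi$ and the divisors $Y_i$.
\end{defn}

The map $X\to\cB_\Delta$ is smooth, because \'etale locally along $X_0$ the function $t$ is a monomial in local equations of the $Y_i$. A projective 3-orbifold with a simple normal crossings divisor is a logarithmic target, with $\Delta$ an orthant.

A rational point $x\in\Delta$ as above gives a logarithmic target
\[
W_x=W\times_{\cB_\Delta}\cA_{\Delta_x}.
\]
For $W=X$ these are the targets $X_v$ of the introduction. If $W$ is logarithmic with $d=3$ and $u\in\Delta$ is a primitive vector, the composite $W_u\to\cA_{\Delta_u}\to\cA_{\Delta_u/\R u}$ is a target with $d=2$. We denote it by $\partial_uW$.

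Let $J\to W$ be the relative inertia stack of $W\to\cB_\Delta$. It is finite over $W$ and commutes with base change. It is smooth over $\cB_\Delta$, since it is locally a union of fixed loci of automorphisms of finite order. For $W=X$, its fiber over $c\neq0$ is $IX_c$.

\subsection{Expansions}

A \emph{graph} in $\Delta$ is a finite polyhedral complex of points, segments and half-lines with rational directions. These are called vertices, edges and legs. A graph has $r$ marked vertices $x_i$, not necessarily distinct.

\begin{defn}
A \emph{family of graphs} over $\Sigma$ is a complex $\Gamma\subset\Sigma\times\Delta$, with the induced lattices, together with $r$ sections $x_i$ onto subcomplexes. Each cone of $\Gamma$ must map onto a cone of $\Sigma$, surjectively on lattices, with fibers that are points, segments or half-lines. In the degeneration case the two heights must agree on $\Gamma$. The fiber over $s$ is a graph $\Gamma(s)$. The associated \emph{expansion} is
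\[
W_\Gamma=W\times_{\cB_\Delta}\cB_\Gamma\longrightarrow\cB_\Sigma .
\]
\end{defn}

Over $U_\sigma$, the stack $\cA_\Gamma$ is covered by a copy of $U_\sigma$ for each vertex, by $[\{xy=\chi^\ell\}/\Gm]$ for each edge of lattice length $\ell\in\sigma^\vee$, and by $U_\sigma\times[\A^1/\Gm]$ for each leg. As $W_\Gamma$ is smooth over $\cB_\Gamma$, it is a flat separated family of $d$-dimensional Deligne--Mumford stacks with only double points. It is usually not proper. The legs of direction $u$ project to a family $\partial_u\Gamma$ of finite subsets of $\Delta_u/\R u$, and they define a divisor $D_u=(\partial_uW)_{\partial_u\Gamma}\subset W_\Gamma$.

Let $s_0\in\Sigma$ be a rational point as above and $v$ a vertex of $\Gamma(s_0)$. The tangent complex $\Gamma_v$ of $\Gamma$ at $(s_0,v)$ is a family of graphs in $\Delta_v$ over $\Sigma_{s_0}$. For small $\eps>0$, the graph $\Gamma(s_0+\eps s)$ agrees near $v$ with $v+\eps\Gamma_v(s)$.

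\begin{lem}\label{lem:cut}
The pull-back $\kappa_{s_0}^*W_\Gamma$ is the union of the \emph{pieces} $(W_v)_{\Gamma_v}$. For each edge of $\Gamma(s_0)$ from $v$ to $w$, of direction $u$, the divisor $D_u$ of the piece at $v$ is glued to the divisor $D_{-u}$ of the piece at $w$.
\end{lem}

\begin{proof}
The map $\kappa_{s_0}$ kills $\chi^\ell$ exactly when $\ell(s_0)>0$. The open set $xy=\chi^\ell$ of such an edge then splits into two branches, which are the open sets of a leg of $\Gamma_v$ and a leg of $\Gamma_w$. All other open sets of the cover pull back to those of a single $\Gamma_v$. By functoriality, $\cA_{\Gamma_v}\to\cB_\Delta$ factors through $\kappa_v\colon\cA_{\Delta_v}\to\cB_\Delta$. Now pull back $W$.
\end{proof}

\begin{constr}\label{con:glue}
Conversely, let $\Gamma_0$ be a graph with rational vertices, of height one in the degeneration case. Let $\Phi$ be a connected smooth complex. For each vertex $v$, let $\Gamma^v$ be a family in $\Delta_v$ over $\Phi$, whose legs point exactly in the directions in which $\Gamma_0$ leaves $v$. Assume $\partial_u\Gamma^v=\partial_{-u}\Gamma^w$ for each edge from $v$ to $w$ of direction $u$.

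Choose $m\ge1$ with all $mv$ integral. Let $\ell$ be the sum of the coordinates on the cones of $\Phi$, and put $\lambda(a,s)=m(a+Q\ell(s))$ on $\R_{\ge0}\times\Phi$. Translate $\Gamma^v(s)$ by $\lambda(a,s)v$ and join the matching legs. The vertices of $\Gamma^v(s)$ have size $O(\lambda/Q)$. So for a large integer $Q$ we get a family of graphs in $\Delta$ over $\R_{\geq0}\times\Phi$, of height $\lambda$ in the degeneration case.

The locus $\lambda=0$ in the tangent complex at $(1/m,0)$ is a copy of $\Phi$, and over it Lemma \ref{lem:cut} returns the families $\Gamma^v$. In the degeneration case this locus is the whole tangent complex.
\end{constr}

\subsection{Tropical curves and charts}

A \emph{tropical curve} $G$ consists of the support $|G|$ of a graph, its marked points, and a finite set $V(G)\subset|G|$ of vertices. We require $V(G)$ to contain the marked points and the \emph{singular points}, those near which $|G|$ is not a straight line. No weights or balancing are imposed. In the degeneration case, $G$ lies in a level set of $h$. A graph $\Gamma$ \emph{carries} $G$ if it has the same marked points, contains $|G|$, and has every point of $V(G)$ as a vertex.

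We write $G_k\to G$ if the supports converge in Hausdorff distance, the marked points converge, and $V(G)$ consists of the singular points of $|G|$ and the accumulation points of the sets $V(G_k)$.

A \emph{cell} is a finite-to-one continuous map $s\mapsto G(s)$ from a cone to tropical curves, commuting with scaling, whose supports, vertices and marked points are semilinear in $s$. Here semilinear means defined by a Boolean combination of rational linear inequalities.

The set $|G|\setminus V(G)$ is a union of open segments, half-lines and lines. Their directions and incidences, with the markings, form the \emph{type} of $G$. Move the vertices and lines inside $\Delta$, keeping the directions and allowing length zero, and with equal heights in the degeneration case. The positions form a cone. To a position we assign the union of the moved parts, whose vertices are the moved vertices and the singular points. This is a cell. To check continuity, note that a singular point which is not a moved vertex is a crossing of two non-parallel parts, and a limit of such crossings is a crossing or a moved vertex.

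\begin{defn}
A \emph{chart} is a strictly convex complex $\Sigma$ with a family of graphs $\Gamma$ and an injective map $s\mapsto G(s)$ that is a cell on each cone. We require that $G(s)$ and $\Gamma(s)$ have the same support and marked points, and that $\{(s,x):x\in V(G(s))\}$ is a subcomplex of $\Gamma$. A chart is \emph{refined} by refining $\Sigma$ and subdividing the pull-back of $\Gamma$.
\end{defn}

Thus $\Gamma(s)$ is $G(s)$ with some extra bivalent vertices. The next statement is a form of the cone structure theorem of \cite{MR1}.

\begin{prop}\label{prop:chart}
Given finitely many cells and charts, there is a chart whose image is the union of their images, and which contains a refinement of each given chart as a subcomplex.
\end{prop}

\begin{proof}
Let $\Pi$ be the disjoint union of all the cones involved. Write $s\sim s'$ if the two points define the same tropical curve. This relation is semilinear by quantifier elimination, is closed by continuity, and has finite classes. So it is a finite union of graphs of linear isomorphisms between rational cones.

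Call a partition into relatively open, strictly convex rational cones \emph{invariant} if no member contains two equivalent points and $\sim$ is a union of graphs of linear isomorphisms between members. Any finite conical semilinear partition of a saturated set has an invariant refinement. To get one, order each class lexicographically, and cut the set of first elements into cones on which, for each $j$, the $j$-th element is either undefined or a linear function with values in one member of the partition.

Let $\Pi'\subset\Pi$ be closed, saturated, of dimension $k$, and invariantly partitioned. The boundaries of the members and the members of dimension less than $k$ form a closed set. Its saturation is closed and has dimension less than $k$. Refine the partition so that this saturation is a union of members. The $k$-dimensional members are now open in $\Pi'$. Their complement is closed, saturated and of smaller dimension, and we repeat the process on it, starting from a partition compatible with the faces of the $k$-dimensional members.

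Beginning with $\Pi$ and its faces, we obtain an invariant partition in which each face of the closure of a member is a union of members. The isomorphisms between equivalent members extend to the closures. As $\sim$ is closed, they carry members to equivalent members. Subdivide barycentrically twice, using equivalent rational barycenters in equivalent cones. The result descends to a simplicial complex $\Sigma=\Pi/\!\sim$.

The set $\{(s,x):x\in|G(s)|\}$ is closed and semilinear. Triangulate it compatibly with the vertices, the marked points and the given families. Refine it and $\Sigma$, as explained after (T3), so that cones map onto cones. Finally take the ray generators of $\Sigma$ so divisible that all vertices, and the maps to the given charts, are integral.
\end{proof}

\section{Admissible substacks and stability}\label{sec:adm}

In this section we define the objects of our moduli stacks and study their limits.

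\subsection{Admissible substacks}

\begin{defn}
Let $S\to\cB_\Sigma$ be a scheme. A finitely presented closed substack $Z\subset W_\Gamma\times_{\cB_\Sigma}S$ is \emph{admissible} if it is proper over $S$ with fibers of dimension at most $d-2$, and is flat over $\cB_\Gamma\times_{\cB_\Sigma}S$. A \emph{marking} consists of lifts $p_i\colon S\to J\times_{\cB_\Delta,x_i}\cB_\Sigma$, $1\leq i\leq r$. Let $\cH_\Gamma\to\cB_\Sigma$ be the stack of marked admissible substacks.
\end{defn}

So $p_i$ is a point with an automorphism, in the interior of the component indexed by $x_i$. By \cite[Theorem 1.1]{OS}, the proper flat closed substacks of a separated, finitely presented family of Deligne--Mumford stacks form a separated algebraic space, locally of finite presentation. Admissibility is an open condition by the fiberwise criterion for flatness. Hence $\cH_\Gamma\to\cB_\Sigma$ is separated, locally of finite type and of Deligne--Mumford type.

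A flat module over $\Ou_S[x,y]/(xy)$ is the same as a pair of flat modules over $\Ou_S[x]$ and $\Ou_S[y]$, identified along $x=y=0$ \cite[Theorem 2.2]{Fe}. Therefore, in the situation of Lemma \ref{lem:cut}, \emph{an admissible substack is the same as a collection of admissible substacks of the pieces that agree on the glued divisors}.

For a geometric point of $\cH_\Gamma$, write $Z_v$ for the part of $Z$ in the component of a vertex $v$, and $Z_e$ for its part in the divisor of an edge or leg $e$. We call $v$ or $e$ \emph{occupied} if this part is nonempty.

All targets derived from the degeneration are finite over $X$. For any other logarithmic target, take $X=W$ in what follows. The \emph{class} of $Z$ is the homomorphism $\chi(Z,-)\colon K^0(X)\to\Z$. By \cite[Theorem 2.1]{KV}, there is a finite flat surjection $X'\to X$ from a quasi-projective scheme. Fix an ample line bundle $L$ on $X'$, and denote base change to $X'$ by a prime. Put
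\[
a_v=\deg L|_{Z_v'},\qquad w_e=\chi(\Ou_{Z_e'}),\qquad b_v=\chi(\Ou_{Z_v'})-\tfrac12\sum_{e\ni v}w_e .
\]
Then
\begin{equation}\label{eq:add}
\sum_va_v=\deg L|_{Z'},\qquad\sum_vb_v=\chi(\Ou_{Z'})-\tfrac12\sum_{\text{legs }e}w_e .
\end{equation}
The powers of $L$ push forward to vector bundles on $X$. So the right-hand sides depend only on the classes of $Z$ and of the $Z\cap D_u$.

\subsection{Tubes and tropicalization}

Suppose that exactly two edges or legs at $v$ are occupied, and that they have opposite directions. After the other divisors are removed, the component of $v$ is a $\Pj^1$-bundle $p$ over a surface $D$, with two sections $D_\pm$. The stack $D$ is affine over $X$. We call $Z_v$ a \emph{tube} if it is the preimage of a finite substack of $D$.

\begin{lem}\label{lem:tube}
In this situation $a_v=0$ implies $b_v\ge0$, and $Z_v$ is a tube if and only if $a_v=b_v=0$.
\end{lem}

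\begin{proof}
A tube clearly has $a_v=b_v=0$. If $a_v=0$, then $p(Z_v)$ is finite. By admissibility, $\Ou_{Z_v}(-D_\pm)$ is the kernel of $\Ou_{Z_v}\to\Ou_{Z_v\cap D_\pm}$. It is also a quotient of $\Ou(-D_\pm)$, so its $R^1p_*$ vanishes. Hence $2b_v$ is the sum of the lengths of the two sheaves $p_*\Ou_{Z_v'}(-D_\pm)$. If it is zero, then $Rp_*\Ou_{Z_v}(-D_+)=0$. The semiorthogonal decomposition of a $\Pj^1$-bundle then shows that $\Ou_{Z_v}$ is a pull-back from $D$, necessarily of $\Ou_{Z_v\cap D_+}$.
\end{proof}

\begin{defn}
Let $z$ be a geometric point of $\cH_\Gamma$ over the stratum of $\sigma$, and let $s$ be interior to $\sigma$. The \emph{tropicalization} $\trop_z(s)$ is the tropical curve supported on the marked and the occupied parts of $\Gamma(s)$. Its vertices are the marked vertices, and the occupied vertices $v$ for which $Z_v$ is not a tube.
\end{defn}

\begin{lem}\label{lem:refine}
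Let $\Gamma$ and $\widetilde\Gamma$ be families over $\Sigma$ with the same marked points, and suppose that $\widetilde\Gamma$ contains a subdivision of $\Gamma$. Then pull-back is an open immersion $\cH_\Gamma\to\cH_{\widetilde\Gamma}$ which preserves classes and tropicalizations. Its image consists of the points whose tropicalization is carried by $\Gamma$.
\end{lem}

\begin{proof}
A subcomplex gives an open substack of the expansion, so we may assume that $\widetilde\Gamma$ subdivides $\Gamma$. Then $\rho\colon\cB_{\widetilde\Gamma}\to\cB_\Gamma$ is proper, its fibers are points or chains of rational curves, and $R\rho_*\Ou=\Ou$ after every base change on $\cB_\Sigma$. An admissible $Z$ is flat over the base change of $\cB_\Gamma$. Hence $\rho^{-1}Z$ is admissible and $R\rho_*\Ou_{\rho^{-1}Z}=\Ou_Z$. So pull-back is a monomorphism that preserves classes.

On a geometric fiber, pull-back inserts tubes at the new occupied vertices. Conversely, such tubes can be deleted and the remaining parts glued. This describes the image and shows that tropicalizations agree.

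Suppose one fiber of a family $\widetilde Z$ is a pull-back. On that fiber the higher direct images under $\rho$ of $\Ou_{\widetilde Z}$ and of its ideal vanish. By cohomology and base change, near that fiber $\rho_*\Ou_{\widetilde Z}$ is the structure sheaf of a flat substack $Z$, and its formation commutes with base change. After shrinking the base, $Z$ is admissible, and the inclusion $\widetilde Z\subset\rho^{-1}Z$ of flat families is an equality. Thus the map is an open immersion.
\end{proof}

\subsection{Flat limits}

Let $R$ be a discrete valuation ring with fraction field $K$. We pass to finite extensions without comment, always extending the valuation. Rational points may therefore be treated as lattice points in (T1).

A graph $\Gamma$ with rational vertices defines a \emph{model} over $R$. It is the pull-back of the expansion for the cone over $\Gamma$, along the $R$-point of $\cA_{\R_{\geq0}}$ given by $1$. In the degeneration case we fix $\Sp R\to C$ with $t\neq0$ in $K$, use graphs of height $\val t$, and put $W_K^\circ=X_K$.

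Let $z=(Z,p_i)$ be a marked admissible substack over $K$, on the expansion for a graph whose only vertex is the origin. We say that $z$ \emph{extends on} $\Gamma$ if the closure of $Z^\circ=Z\cap W_K^\circ$ in the model is admissible and the $p_i$ extend to a marking.

\begin{lem}\label{lem:limit}
There is a rational tropical curve $\Trop(z)$ with the following properties.
\begin{enumerate}[(a)]
\item $z$ extends on $\Gamma$ if and only if $\Gamma$ carries $\Trop(z)$. The closed fiber then has tropicalization $\Trop(z)$.
\item The unbounded parts of $\Trop(z)$ of direction $u$ project to $\Trop(Z\cap D_u)$.
\item As $\eps\to0$, the curve $\eps\Trop(z)$ tends to the tropicalization of $z$ itself.
\end{enumerate}
\end{lem}

\begin{proof}
By properness, each $p_i$ extends to an $R$-point of $J$. By (T1) it determines a point $x_i\in\Delta$, and $p_i$ extends to a marking exactly when $x_i$ is the $i$-th marked vertex.

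We next find one graph on which $z$ extends, following \cite{Te}. Let $W_R'$ be the base change of $W'$ to $R$, taken over $C$ in the degeneration case. It is a projective $R$-scheme. Let $\widetilde W=W_R'\times_{\cA_\Delta}U_\Delta$ be its $T_\Delta$-torsor, and let $\overline W$ be an equivariant compactification by a projective bundle. The scheme $(Z^\circ)'$ lies in the fiber of $\widetilde W_K\to U_\Delta$ over the identity. Translating its closure in $\overline W_K$ gives an equivariant map $T_{\Delta,K}\to\Hilb(\overline W/R)$.

Let $\cV$ be the normalization of the closure of $T_{\Delta,K}$ in
\[
U_{\Delta}\times\Hilb(\overline W/R)\times(\Pj^1)^{\dim\Delta}.
\]
It is a normal toric $R$-scheme, proper over $U_{\Delta,R}$. So it is given by a rational polyhedral decomposition of $\Delta$ \cite[IV.3]{KKMS}. We extend $R$ and normalize to make the vertices integral.

The universal family, restricted to $\widetilde W\times_R\cV$, is flat over $\cV$. It is therefore the closure of the family of translates of $(Z^\circ)'$, and lies in $\widetilde W\times_{U_{\Delta,R}}\cV$. Divide by $T_\Delta$ and descend along $X'\to X$. We find that the closure of $Z^\circ$ in the pull-back of $W$ to $[\cV/T_\Delta]$ is flat over $[\cV/T_\Delta]$ and proper over $R$.

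The torus acts freely on $\widetilde W$, and the fibers of the family have dimension at most one. So the fibers are empty over points of $\cV$ whose stabilizer has dimension at least two. The occupied polyhedra thus form a graph. In the degeneration case, $t$ is a unit multiple of $\chi^h$ on $\widetilde W$, which forces each occupied vertex to have height $\val t$. After adding the vertices $x_i$, by Lemma \ref{lem:refine}, we have a graph on which $z$ extends.

Let $\Trop(z)$ be the tropicalization of this closed fiber. Any two graphs have subdivisions contained in a third, and closures are unique. So (a) follows from Lemma \ref{lem:refine}. The intersection of the closure with $D_u$ is proper and flat over $R$, so it is the closure of $Z\cap D_u$. This gives (b), and the assertion about supports in (c).

For the vertices in (c), only one case needs an argument: $z$ is unmarked and its occupied directions are $\pm u$. We must show that $Z$ is a tube if and only if $\Trop(z)$ has no vertices. If there are no vertices, the closed fiber consists of tubes, and $Z$ is a tube by \eqref{eq:add} and Lemma \ref{lem:tube}. If $Z$ is a tube, it is invariant under the one-parameter subgroup $u$. Then $\Trop(z)$ is invariant under translation by $u$, so its finite set of vertices is empty.
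\end{proof}

Now let $\Gamma$ be any family over $\Sigma$, and let $z$ be a $K$-point of $\cH_\Gamma$. In the degeneration case fix an extension $\Sp R\to C$. Choose a rational point $s_0$ in the interior of the cone over which $z$ lies. The image of $z$ in $\cB_\Sigma$ lifts to the base point of $\cA_{\Sigma_{s_0}}$. Since $\kappa_{s_0}$ is finite, (T1) identifies its extensions to $R$ with the rational points $s\in\Sigma_{s_0}$. (In the degeneration case with $s_0=0$, use instead the points $s\in\Sigma$ of height $\val t$; there is then one piece, namely $X$.)

By Lemma \ref{lem:cut}, $z$ is glued from pieces $z_v$. It extends over $s$ if and only if each $z_v$ extends on $\Gamma_v(s)$, because the extensions automatically agree on the divisors by flatness. By Lemma \ref{lem:limit}(b), for small $\eps>0$ we can translate $\eps\Trop(z_v)$ to $v$ and join the matching unbounded parts. Call the result $G^\eps(z)$. Parts (c) and (a) give
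\begin{equation}\label{eq:germ}
G^\eps(z)\to\trop_z(s_0),\qquad G^\eps(z)=\trop_{\bar z}(s_0+\eps s),
\end{equation}
where the second formula holds whenever $z$ extends over $s$ with closed point $\bar z$.

\subsection{Stable substacks}

\begin{defn}
Let $(\Sigma,\Gamma)$ be a chart. A geometric point $z$ of $\cH_\Gamma$ over $\sigma$ is \emph{stable} if $\trop_z(s)=G(s)$ for one, equivalently every, interior point $s$ of $\sigma$.
\end{defn}

\begin{prop}
The stable points form an open substack $\cM_\Sigma\subset\cH_\Gamma$.
\end{prop}

\begin{proof}
Over each stratum of $\cA_\Sigma$, occupancy and the numbers $a_v,b_v$ are locally constant. By Lemma \ref{lem:tube}, stability is a constructible condition. Suppose $z$ specializes to a stable point $\bar z$ over a discrete valuation ring. Then \eqref{eq:germ} and the continuity of the chart give $\trop_z(s_0)=\lim G(s_0+\eps s)=G(s_0)$. So stability is preserved under generization.
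\end{proof}

By Lemma \ref{lem:refine}, a refinement $\Sigma'\to\Sigma$ of charts gives
\begin{equation}\label{eq:compare}
\cM_{\Sigma'}=\cM_\Sigma\times_{\cB_\Sigma}\cB_{\Sigma'} .
\end{equation}

\section{Properness of the moduli of stable substacks}\label{sec:proper}

Fix a target and a \emph{numerical datum} $\theta$. It consists of a class for $Z$, the number $r$, a finite set $\mathbf u$ of primitive directions, and a class $\theta_u$ for each $u\in\mathbf u$. The set $\mathbf u$ is empty in the degeneration case and for $d=2$. Let $G_{\mathbf u}$ be the tropical curve with one vertex at the origin and with legs $\mathbf u$.

A geometric point $z$ \emph{has datum} $\theta$ if $Z$ and the $Z\cap D_u$ have the given classes and $\eps\trop_z(s)\to G_{\mathbf u}$. Besides fixing the occupied directions, the last condition only excludes the tropical curves that are empty or consist of parallel lines without vertices.

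\subsection{Boundedness}

\begin{prop}\label{prop:bound}
The tropicalizations of all points with datum $\theta$, on all expansions, have finitely many types. For each family $\Gamma$, the points of $\cH_\Gamma$ with datum $\theta$ lie in a quasi-compact open substack.
\end{prop}

\begin{proof}
Over $C\setminus0$ this is the boundedness of the usual Hilbert scheme, so consider the remaining points. Below, bounded means bounded in terms of $W$ and $\theta$.

\emph{Directions.} A linear form $f\in\Lambda_\Delta^\vee$ defines a line bundle on $\cA_\Delta$, hence on $W$. On the component of $v$ it is $\Ou(\sum_ef(u_e)D_e)$, where the $u_e$ are the outgoing primitive directions. Its degree on $Z_v'$ is $\sum_ew_ef(u_e)$. Since $L$ is ample, this degree is at most a constant times $a_v$ in absolute value.

So the weighted graph is balanced at the vertices with $a_v=0$. By \eqref{eq:add} there are boundedly many other vertices, and we balance each of them by attaching a half-line whose weighted direction is bounded. In a balanced graph, the sum of $w_e|f(u_e)|$ over the edges and legs crossing a general level set of $f$ does not depend on the level. It is therefore bounded by the contribution of the legs. Hence the vectors $w_eu_e$ lie in a finite set.

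\emph{Vertices with two non-parallel occupied directions.} We argue as in \cite{NS}. Choose finitely many integral linear maps to $\R^2$ that are jointly injective, each of which keeps non-parallel vectors of our finite set non-parallel. Each image of the balanced graph is a plane tropical curve with bounded Newton polygon, so it has boundedly many singular points. A vertex with two non-parallel directions maps to a singular point under each map. Thus there are boundedly many such vertices.

\emph{The other vertices.} There are only finitely many possible targets $W_v$ and sets of occupied directions at $v$. Complete each such set to a projective subdivision of $\Delta_v$. Then $Z_v'$ lies in one of finitely many projective schemes. Each has an ample class which is a combination of $L$ and toric boundary divisors, so $Z_v'$ has bounded degree. The Euler characteristic of a subscheme of dimension at most one and of bounded degree is bounded below \cite{Gr}. Hence every $b_v$ is bounded below.

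Call $v$ special if it is marked, has $a_v>0$, or has two non-parallel occupied directions. The number of special vertices is bounded. By balancing, any other occupied vertex is isolated or is as in Lemma \ref{lem:tube}. If it is isolated, then $Z_v$ is finite, as $W_v^\circ$ is affine over $X$, and $b_v\geq1$. Otherwise either $Z_v$ is a tube and $b_v=0$, or $b_v\ge\frac12$. Now \eqref{eq:add} bounds the number of vertices of the tropicalization. With the bounds on directions and legs, this leaves finitely many types.

Equation \eqref{eq:add} also bounds each $b_v$ from above. So the $Z_v'$ have finitely many Hilbert polynomials. A subscheme descends along the finite flat cover when its two pull-backs to the self-product of the cover agree, which is a closed condition. Hence the $Z_v$ form a bounded family, and the second assertion follows.
\end{proof}

\subsection{Separatedness and properness}

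A chart is \emph{complete} for $\theta$ if it is connected, $G(0)=G_{\mathbf u}$, and its image contains the tropicalization of every point with datum $\theta$ on every expansion. Complete charts exist by Propositions \ref{prop:bound} and \ref{prop:chart}. For such a chart, let $\cM^\theta\subset\cM_\Sigma$ be the open and closed substack with datum $\theta$. Adding cones to a complete chart does not change $\cM^\theta$.

\begin{thm}\label{thm:proper}
For a complete chart, $\cM^\theta$ is a Deligne--Mumford stack, proper over $\C$ in the logarithmic case and over $C$ in the degeneration case.
\end{thm}

\begin{proof}
The stack is of finite type by Proposition \ref{prop:bound}. Let $z$ be a $K$-point, and use the notation before \eqref{eq:germ}.

\emph{Uniqueness.} If $z$ has a stable extension over $s$, then $G(s_0+\eps s)=G^\eps(z)$ for small $\eps$. The chart is injective, so this determines $s$. The extension over $s$ is unique up to unique isomorphism, because $\cH_\Gamma\to\cB_\Sigma$ is separated. Hence the diagonal of $\cM^\theta$ is proper. The stabilizers are affine, so they are finite, and the stack is Deligne--Mumford.

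\emph{Existence.} Extend each $z_v$ on a graph whose support is that of $\Trop(z_v)$. If $s_0\ne0$, glue these graphs by Construction \ref{con:glue} with $\Phi=\R_{\geq0}$. The extensions glue as well. Their closed fiber has the same classes as $z$, and its tropicalizations include $G^\eps(z)$ for all small $\eps>0$. It has datum $\theta$: if $G^\eps(z)$ consisted of parallel lines without vertices, so would its limit $G(s_0)$.

By completeness, $G^\eps(z)=G(s(\eps))$ for a unique $s(\eps)\in\Sigma$. The path $s(\eps)$ is semilinear, so it is affine linear and lies in one cone for small $\eps$. It tends to $s_0$, by \eqref{eq:germ} and the continuity and injectivity of the chart. Thus $s(\eps)=s_0+\eps s$ with $s$ rational. The graph $\Gamma_v(s)$ carries $\Trop(z_v)$. So $z$ extends over $s$ by Lemma \ref{lem:limit}(a), and the closed point is stable by \eqref{eq:germ}.
\end{proof}

\section{Logarithmic orbifold Donaldson--Thomas theory}\label{sec:DT}

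In this section we construct virtual classes and descendent classes. Everything holds both in Chow groups and in K-theory. In K-theory, a fundamental class means the class of the structure sheaf.

We use the virtual pull-back attached to a perfect relative obstruction theory. It is functorial for compatible triples, commutes with Gysin maps, and commutes with push-forward along proper morphisms of Deligne--Mumford type. See \cite{Man,HW} and \cite[Appendix B]{BS} for Chow groups, and \cite{Qu} for K-theory.

\subsection{Perfect obstruction theory}

First let $r=0$. Let $q$ be the projection from the universal expansion to $\cH_\Gamma$, and $\bI$ the universal ideal sheaf. A subscript $0$ denotes the trace-free part.

\begin{prop}\label{prop:pot}
The complex $\mathbb T=Rq_*\RHom(\bI,\bI)_0[1]$ is perfect of amplitude $[0,1]$ if $d=3$, and is a vector bundle if $d=2$. The Atiyah class makes $\mathbb T^\vee$ an obstruction theory for $\cH_\Gamma\to\cB_\Sigma$. In particular, this map is smooth if $d=2$.
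\end{prop}

\begin{proof}
The universal substack is flat over the base change of $\cB_\Gamma$, over which the expansion is smooth. So $\bI$ is perfect. The complex $\RHom(\bI,\bI)_0$ is supported on the universal substack, which is proper. Hence $\mathbb T$ is perfect and commutes with base change.

Consider the ideal $I$ of $Z$ on a geometric fiber. The fiber is Cohen--Macaulay and $Z$ has codimension at least two, so $\mathcal Hom(I,I)_0=0$. Let $d=3$. Away from the divisors $D_e$ the fiber is smooth. There $I$ has projective dimension at most two, and at most one outside a finite set. Along $D_e$ the projective dimension is at most one, since the derived restriction of $I$ is the ideal of a finite substack of a smooth surface. Thus $\mathcal Ext^1(I,I)$ is supported in dimension at most one, $\mathcal Ext^2(I,I)$ has finite support, and the higher sheaves vanish. The local-to-global spectral sequence gives the amplitude. For $d=2$ only $\mathcal Ext^1(I,I)$ occurs, and it has finite support.

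Over a square-zero extension, deforming $Z$ is equivalent to deforming $I$ together with the trivialization of its determinant. Indeed, a flat deformation of $I$ is a line bundle away from $Z$, where the trivialization identifies it with $\Ou$. The family has Cohen--Macaulay fibers, so this identification extends uniquely across $Z$ to a map to $\Ou$. That map is injective on fibers and so has flat cokernel. Conversely, the trivialization of the determinant of an ideal extends uniquely across $Z$.

For a square-zero extension with ideal $\mathcal J$, the obstruction to this deformation problem lies in $H^2(\RHom(I,I)_0\otimes q^*\mathcal J)$. It is the product of the trace-free Atiyah class and the Kodaira--Spencer class, and the solutions form a torsor under $H^1$. This is \cite[IV.3.1]{Il}, which holds on any ringed topos, together with the fact that the trace is the derivative of the determinant \cite{HT,STV}. By the projection formula, the Atiyah class is a map $\mathbb T^\vee\to\mathbb L_{\cH_\Gamma/\cB_\Sigma}$. The criterion of \cite[Theorem 4.5]{BF} shows that it is an obstruction theory.
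\end{proof}

Adding markings is a smooth morphism. So for any $r$ we obtain $[\cM^\theta]^\vir$, the virtual pull-back of $[\cB_\Sigma]$. The obstruction theories are compatible with \eqref{eq:compare}, since in Lemma \ref{lem:refine} the ideal pulls back to the ideal and $R\rho_*\Ou=\Ou$.

We also need a relative form. Let $D$ be a union of divisors $D_u$ or, after a base change as in Lemma \ref{lem:cut}, of glued divisors. Tensor $0\to I_D\to\Ou\to\Ou_D\to0$ with $\RHom(\bI,\bI)_0$. The derived restriction of $\bI$ to $D$ is the ideal of the intersection, and the Atiyah class is functorial at the level of complexes. We obtain a compatible triple in which the dual of
\begin{equation}\label{eq:rel}
Rq_*\big(\RHom(\bI,\bI)_0\otimes I_D\big)[1]
\end{equation}
is an obstruction theory for the map $Z\mapsto Z\cap D$. It is perfect, because \eqref{eq:rel} is the fiber of a map from $\mathbb T$ to a vector bundle.

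\subsection{Evaluation stacks and descendent classes}\label{ss:ev}

The perfect complex $p_i^*\bI$ carries an automorphism of finite order. Let $(p_i^*\bI)_\zeta$ be its summand with eigenvalue $\zeta$. Fix $k_1,\dots,k_r\ge0$ and put
\[
\alpha=\prod_i\ch_{k_i}(p_i^*\bI),\qquad\ch_k(p_i^*\bI)=\sum_\zeta\zeta\operatorname{ch}_k\big((p_i^*\bI)_\zeta\big).
\]
In K-theory put $\alpha=\bigotimes_ip_i^*\bI$ instead.

Let $W$ be a logarithmic target with $d=3$, and $\Sigma$ a complete chart for $\theta$. For $u\in\mathbf u$, choose a complete chart $\Sigma^u$ for $(\partial_uW,\theta_u)$ that contains all the sets $\partial_u\Gamma(s)$. Its moduli stack $\cM^u$ is proper, and is smooth over $\cA_{\Sigma^u}$. For a smooth refinement $\Xi$ of $\prod_u\Sigma^u\times\Delta^r$, the \emph{evaluation stack}
\[
E=\Big(\prod_u\cM^u\times J^r\Big)\times_{\prod_u\cA_{\Sigma^u}\times\cA_\Delta^r}\cA_\Xi
\]
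is a proper Deligne--Mumford stack, smooth over $\cA_\Xi$. It is a smooth compactification of $\prod_u\Hilb^{\theta_u}((\partial_uW)^\circ)\times(IW^\circ)^r$.

The legs and marked points define a piecewise linear map $\Sigma\to\Xi$. We refine both complexes so that it is weakly semistable. Restricting to the $D_u$ and recording the marking then gives $\ev\colon\cM^\theta\to E$.

\begin{defn}
The \emph{descendent class} and the \emph{logarithmic DT invariants} of $W$ are
\[
\DT(W,\theta)=\ev_*\big(\alpha\cap[\cM^\theta]^\vir\big),\qquad
\Big\langle\prod_i\tau_{k_i}\ \Big|\ \xi\Big\rangle_W^\theta=\int_E\xi\cap\DT(W,\theta),\quad\xi\in H^*(E).
\]
\end{defn}

Write $\cM=\cM^\theta$ and $\cN=E\times_{\cA_\Xi}\cA_\Sigma$. The map $\cM\to\cN$ has the obstruction theory \eqref{eq:rel}. By functoriality, $[\cM]^\vir$ is the virtual pull-back of $[\cN]$.

\begin{lem}\label{lem:bc}
Let $g\colon E'\to E$ be a morphism of smooth proper Deligne--Mumford stacks lying over a map of smooth complexes $\Xi'\to\Xi$, with $E'\to\cA_{\Xi'}$ smooth. Let $\Phi$ be a refinement of $\Sigma\times_\Xi\Xi'$. Put $\cN'=E'\times_{\cA_{\Xi'}}\cA_\Phi$ and $\cM'=\cM\times_{\cN}\cN'$, and let $[\cM']^\vir$ be the virtual pull-back of $[\cN']$. Then $\nu\colon\cM'\to\cM\times_EE'$ is proper, and
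\[
\nu_*[\cM']^\vir=g^![\cM]^\vir.
\]
The same holds for a product of several evaluation maps.
\end{lem}

\begin{proof}
By (T3), $\cN\to E$ is flat, so $g^![\cN]=[\cN\times_EE']$. By (T3) again, $\cN\times_EE'=E'\times_{\cA_{\Xi'}}\cA_{\Sigma\times_\Xi\Xi'}$. By (T2), $\cN'$ is proper over this stack, and $[\cN']$ pushes forward to its fundamental class. Now apply the virtual pull-back along $\cM\to\cN$.
\end{proof}

\begin{cor}
Under pull-back along refinements of evaluation stacks, the classes $\DT(W,\theta)$ define one element of $\varinjlim A^*(E)$, or of $\varinjlim K(E)$, independent of all choices.
\end{cor}

\begin{proof}
By Proposition \ref{prop:chart}, two sets of choices have a common refinement, after adding cones over which the moduli stacks are empty. For a refinement, \eqref{eq:compare} identifies the new moduli stack with the stack $\cM'$ of Lemma \ref{lem:bc}. The projection formula shows that the new class is $g^*\DT(W,\theta)$.
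\end{proof}

\section{Degeneration formula -- cycle version}\label{sec:cycle}

In this section we prove Theorems \ref{thm:cycle} and \ref{thm:K}. Fix a complete chart $\Sigma$ for the target $X$, the class $P$ and $r$ markings. Let $\cM^P\to C$ be its moduli stack. The only tropical curve of height zero in the chart is the origin, so every ray of $\Sigma$ has positive height.

Over $C\setminus0$ we have $\cB_\Sigma=C\setminus0$, and the expansion is $X$ itself. So the fiber of $\cM^P$ over $c\ne0$ is $\Hilb^P(X_c)\times(IX_c)^r$. By Serre duality, $\mathbb T^\vee$ restricts to the usual obstruction theory of the Hilbert scheme. Virtual pull-back commutes with $i_c^!$, and this proves \eqref{eq:c} in both theories.

\subsection{Decomposition of the central fiber}

For each nonzero cone $\sigma$, choose a rational interior point $s_\sigma$ of height one. Write $\kappa_\sigma\colon\cA^\sigma\to\cB_{\Sigma,0}$ for the map $\kappa_{s_\sigma}$, whose source is $\cA^\sigma=\cA_{\Sigma_{s_\sigma}}$.

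\begin{lem}\label{lem:dec}
In Chow groups and in K-theory respectively,
\[
i_0^![\cB_\Sigma]=\sum_{\dim\sigma=1}\kappa_{\sigma*}[\cA^\sigma],\qquad
i_0^!\,\Ou_{\cB_\Sigma}=\sum_{\sigma\neq0}(-1)^{\dim\sigma-1}\kappa_{\sigma*}\Ou_{\cA^\sigma}.
\]
\end{lem}

\begin{proof}
Let $m$ be a common multiple of the heights of the ray generators, and let $C'\to C$ extract an $m$-th root of $t$. Give $\Sigma$ the lattices $h^{-1}(m\Z)$ and the height $h/m$. The resulting stack $\cB'$ over $C'$ is the normalization of $\cB_\Sigma\times_CC'$. The two stacks agree away from $0$, and $i_0^!$ kills classes supported over $0$. So the left-hand sides are the push-forwards of $[\cB_0']$ and $\Ou_{\cB_0'}$.

Every ray generator now has height one. Hence $\cB_0'$ is the reduced toric boundary. The lattice of a nonzero cone is now the direct sum of $\ker h$ and the span of any one ray generator, so the closed stratum of $\sigma$ is $\cA^\sigma$. This gives the first formula. The second follows from the exact sequence
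\[
0\to\Ou_{\cB_0'}\to\bigoplus_{\dim\sigma=1}\Ou_{\cA^\sigma}\to\bigoplus_{\dim\sigma=2}\Ou_{\cA^\sigma}\to\cdots .
\]
To check exactness on the open set of a cone $\omega$, take the part of weight $f\in\omega^\vee$. It is zero if the polytope $\omega\cap f^\perp\cap\{h=1\}$ is empty. Otherwise it is the augmented cellular cochain complex of that polytope.
\end{proof}

\subsection{Gluing}

Let $G=G(s_0)$ be rational of height one. By Lemma \ref{lem:cut}, an object of $\cM^P\times_{\cB_\Sigma}\cA_{\Sigma_{s_0}}$ is glued from flat pieces, indexed by the vertices of $\Gamma(s_0)$. By continuity of the chart, the piece at a vertex outside $V(G)$ consists of tubes. So it has the same class as its intersections with its two divisors. The classes of the remaining pieces, and of the divisors along the edges of $G$, therefore form a splitting datum $(G,\theta)$. They are locally constant, and we obtain a finite decomposition
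\begin{equation}\label{eq:split}
\cM^P\times_{\cB_\Sigma}\cA_{\Sigma_{s_0}}=\coprod_\theta\cM_{s_0,\theta}.
\end{equation}

Now let $(G,\theta)$ be any splitting datum. At a vertex $v$ it gives a numerical datum for $X_v$, consisting of $\theta_v$, the markings at $v$, the outgoing directions and the adjacent $\theta_e$. Let $\Sigma^v\to\Xi^v$ and $\cM^v\to E^v$ be as in \S\ref{ss:ev}. An edge $e$ from $v$ to $w$ of direction $u$ gives the target $\partial_uX_v=\partial_{-u}X_w$. We use the same chart $\Sigma^e$ for it at both ends, with moduli stack $\cM^e$.

Choose a smooth refinement $\Xi^G$ of $\prod_e\Sigma^e\times\prod_i\Delta_{x_i}$ that maps to every $\Xi^v$. Let $E_{G,\theta}$ be the pull-back of $\prod_e\cM^e\times\prod_iJ_{x_i}$ to $\cA_{\Xi^G}$, where $J_x$ is the relative inertia stack of $X_x$. The projections define $\delta\colon E_{G,\theta}\to\prod_vE^v$.

Let $\Phi$ be a smooth refinement of $\prod_v\Sigma^v\times_{\prod_v\Xi^v}\Xi^G$. Define $\cM_{G,\theta}$ to be the stack $\cM'$ of Lemma \ref{lem:bc}, applied to $\prod\cM^v\to\prod E^v$ and $g=\delta$. That lemma proves \eqref{eq:nu} in both theories. Concretely, $\cM_{G,\theta}$ parameterizes a map to $\cA_\Phi$ together with stable marked substacks of the expansions of the $X_v$, which have the classes $\theta$ and agree along each edge.

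\begin{prop}\label{prop:glue}
If $G$ is not in the image of $\Sigma$, then $\cM_{G,\theta}$ is empty. If $G=G(s_0)$, then after refining $\Phi$ there is a strictly convex refinement $\Psi$ of $\Sigma_{s_0}$ such that
\[
\cM_{G,\theta}\cong\cM_{s_0,\theta}\times_{\cA_{\Sigma_{s_0}}}\cA_\Psi .
\]
Under this isomorphism, $[\cM_{G,\theta}]^\vir$ is the virtual pull-back of $[\cA_\Psi]$ for the obstruction theory of $\cM^P\to\cB_\Sigma$.
\end{prop}

\begin{proof}
Apply Construction \ref{con:glue} to $G$ and the families pulled back from the $\Sigma^v$. Joining the tropical curves $G^v(s)$ of the charts $\Sigma^v$ in the same way makes $\Sigma'=\R_{\ge0}\times\Phi$ a chart. It is injective: the height of the joined curve gives $\lambda$, its parts near the points $\lambda v$ give the $G^v(s)$, and $\Phi$ injects into $\prod\Sigma^v$.

The tangent complex of $\Sigma'$ at $G$ is $\Phi$. Admissible substacks glue, and stability is a condition at each vertex separately. Hence $\cM_{G,\theta}$ is the part with classes $\theta$ of $\cM_{\Sigma'}\times_{\cB_{\Sigma'}}\cA_\Phi$. If it has a point, that point has class $P$, and its tropicalizations converge to $G$. By completeness, $G$ then lies in the image of $\Sigma$.

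Assume $G=G(s_0)$. By Proposition \ref{prop:chart}, take a chart $\Sigma''$ containing refinements of $\Sigma$ and of $\Sigma'$. Let $\Theta$ be a smooth refinement of its tangent complex at $G$. Then $\Theta$ contains a refinement $\Psi$ of $\Sigma_{s_0}$ and a refinement of $\Phi$ as subcomplexes. Replace $\Phi$ by the latter. Let $\cM''$ be the part with classes $\theta$ of $\cM_{\Sigma''}\times_{\cB_{\Sigma''}}\cA_\Theta$.

Since $\Sigma$ is complete, $\cM''$ lies over the open substack $\cA_\Psi$. We claim that it also lies over $\cA_\Phi$. Take a point of $\cM''$ over a cone of $\Theta$ with interior point $s$. Its piece at $v\in V(G)$ has the numerical datum of $v$, by continuity of the chart $\Sigma''$. As $\Sigma^v$ is complete, the tropicalization of this piece at $s$ lies in $\Sigma^v$. These tropicalizations match along the edges of $G$, since the intermediate pieces are tubes. So they define a point of $\Phi$, and the curves $G(s_0+\eps s)$ lie in the image of $\Sigma'$ for small $\eps$. This proves the claim.

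Applying \eqref{eq:compare} to $\Sigma'$ and to $\Sigma$ now identifies $\cM''$ with both sides of the asserted isomorphism, compatibly with the obstruction theories of Proposition \ref{prop:pot}.

It remains to compare virtual classes, and we may use the expansion given by $\Sigma'$. Let $D$ be the union of the divisors of the edges of $G$. Its ideal $I_D$ is the direct sum, over $v$, of the ideals of the boundary divisors in the pieces. The Atiyah class restricts to the Atiyah classes of the pieces. So the obstruction theory \eqref{eq:rel} of $\cM_{G,\theta}\to E_{G,\theta}\times_{\cA_{\Xi^G}}\cA_\Phi$ is the sum of the pull-backs of the obstruction theories \eqref{eq:rel} of the $\cM^v$. This is the obstruction theory used in Lemma \ref{lem:bc}. Functoriality of virtual pull-backs finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cycle} and \ref{thm:K}]
We have already proved \eqref{eq:c} and \eqref{eq:nu}. Proposition \ref{prop:glue} provides $\iota$. It also shows that $\iota_*[\cM_{G,\theta}]^\vir$ is obtained as follows: push $[\cA_\Psi]$ forward to $\cA_{\Sigma_{s_0}}$, pull it back virtually to $\cM_{s_0,\theta}$, and push forward to $\cM_0^P$.

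By (T2), the first push-forward is always the structure sheaf in K-theory. In Chow groups it is the fundamental class if $s_0$ lies on a ray. Otherwise it is zero, because $\cA_{\Sigma_{s_0}}$ then has negative dimension. Both formulas for $i_0^!$ now follow by applying the virtual pull-back along $\cM^P\to\cB_\Sigma$ to Lemma \ref{lem:dec} and using \eqref{eq:split}.
\end{proof}

\section{Degeneration formula -- numerical version}\label{sec:num}

For $\gamma_i\in H^*(IX_c)$, put $\gamma=\gamma_1\otimes\dots\otimes\gamma_r$ and
\[
\Big\langle\prod_{i=1}^r\tau_{k_i}(\gamma_i)\Big\rangle_{X_c}^P=\int_{[\Hilb^P(X_c)]^\vir\times[(IX_c)^r]}\alpha\cup\gamma .
\]
These are the descendent invariants of \cite{Zh}, up to the involution of $IX_c$ and a shift of the index $k_i$ on each twisted sector. By deformation invariance we may assume that $c$ is close to $0$.

\subsection{Specialization of descendent classes}

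Choose a smooth projective subdivision $\Omega$ of the $r$-fold fiber power of $\Delta=\R^n_{\ge0}$ over $\R_{\geq0}$. Let $X^{[r]}$ be the pull-back of $J\times_C\dots\times_CJ$ along $\cB_\Omega\to\cB_\Delta\times_C\dots\times_C\cB_\Delta$. It is smooth over $\cB_\Omega$, so it is a smooth Deligne--Mumford stack. It is projective over $C$, with fibers $(IX_c)^r$ for $c\ne0$. Refine $\Sigma$ so that the marked points define a map of complexes $\Sigma\to\Omega$. We obtain $\ev\colon\cM^P\to X^{[r]}$.

For a splitting datum, let $x=(x_1,\dots,x_r)\in\Omega$. The tangent complex $\Omega_x$ subdivides $\prod_i\Delta_{x_i}$. By functoriality of $\kappa$, the stack $\kappa_x^*X^{[r]}$ is the pull-back of $\prod_iJ_{x_i}$ to $\cA_{\Omega_x}$. Choose $\Xi^G$ so that it maps to $\Omega_x$. We then get
\[
j\colon E_{G,\theta}\longrightarrow\kappa_x^*X^{[r]}\longrightarrow X^{[r]}_0 .
\]
The composite $\cM_{G,\theta}\to E_{G,\theta}\to X_0^{[r]}$ equals $\ev\circ\,\iota$.

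\begin{prop}\label{prop:desc}
In $A_*(X_0^{[r]})$ we have
\[
i_0^!\ev_*\big(\alpha\cap[\cM^P]^\vir\big)=\sum_{G,\theta}j_*\delta^*\prod_v\DT(X_v,\theta),
\]
with finitely many nonzero terms. The same holds in K-theory, with the signed sum of Theorem \ref{thm:K}.
\end{prop}

\begin{proof}
On $\cM_{G,\theta}$, the complex $p_i^*\bI$ pulled back from $\cM^P$ equals the one pulled back from $\cM^{x_i}$. Cap \eqref{eq:0} with $\alpha$ and push it forward through $E_{G,\theta}$. Then apply \eqref{eq:nu}, the projection formula, and the compatibility of $\delta^!$ with proper push-forward. The K-theoretic statement follows in the same way.
\end{proof}

\subsection{Arbitrary insertions}

Proposition \ref{prop:desc} computes the invariants whenever $\gamma$ is the specialization of a class on $X_0^{[r]}$. We now reduce to that case.

The groups $H^k((IX_c)^r)$ form polarizable variations of Hodge structure on a punctured disc. Indeed, they are direct summands of the cohomology of a smooth projective family, obtained by resolving a finite cover. By \cite{Sch} they have limit mixed Hodge structures. Let $I^{a,b}$ be Deligne's bigrading, and write the monodromy as $T_se^N$. Here $T_s$ has finite order and preserves each $I^{a,b}$, and $N$ has type $(-1,-1)$. On $H^{2q}$, the map $N^2\colon I^{q+1,q+1}\to I^{q-1,q-1}$ is an isomorphism.

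For $\gamma$ of odd degree put $\gamma^\natural=0$. For $\gamma$ of degree $2q$, let $\gamma'$ be the $(q,q)$-component of the average of $\gamma$ over the powers of $T_s$, and put
\[
\gamma^\natural=\gamma'-N\eta,\qquad\text{where }\eta\in I^{q+1,q+1}\text{ and }N^2\eta=N\gamma'.
\]
Extend this definition linearly.

\begin{lem}\label{lem:hodge}
The class $\gamma^\natural$ is the specialization of a class $\widetilde\gamma\in H^*(X_0^{[r]})$. For any such $\widetilde\gamma$ and any $\mathfrak z\in A_*(X^{[r]})$,
\[
\int_{i_c^!\mathfrak z}\gamma=\int_{i_0^!\mathfrak z}\widetilde\gamma .
\]
\end{lem}

\begin{proof}
By construction $\gamma^\natural$ is fixed by $T_s$ and killed by $N$. The coarse space of $X^{[r]}$ has quotient singularities, so its constant sheaf is an intersection complex up to shift. It is projective over $C$. The local invariant cycle theorem \cite[6.2.9]{BBD} therefore says that every monodromy invariant class is a specialization. This gives $\widetilde\gamma$, and $\int_{i_c^!\mathfrak z}\gamma^\natural=\int_{i_0^!\mathfrak z}\widetilde\gamma$.

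We may assume that $\mathfrak z$ is an irreducible cycle of codimension $p$. Its restrictions to the smooth fibers form a monodromy invariant rational class $y$, of type $(p,p)$ on every fiber. In the limit, $y$ is a rational element of $F^p\cap\ker N\subset F^p\cap W_{2p}$, so $y\in I^{p,p}$.

The Poincar\'e pairing is a monodromy invariant morphism of mixed Hodge structures. In the complementary degree $2q$, pairing with $y$ is therefore unchanged by averaging over $T_s$ and by projecting to $I^{q,q}$. It vanishes on $N\eta$ because $Ny=0$. Hence $\int y\cup\gamma=\int y\cup\gamma^\natural$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num}]
Define the coefficients by the K\"unneth decomposition
\begin{equation}\label{eq:g}
\delta_*j^*\widetilde\gamma=\sum_{\mathbf a}g_{G,\theta}^{\mathbf a}\bigotimes_v\xi_{a_v}^v\ \in\ H^*\Big(\prod_vE^v\Big).
\end{equation}
Apply Lemma \ref{lem:hodge} to $\mathfrak z=\ev_*(\alpha\cap[\cM^P]^\vir)$. By \eqref{eq:c}, its left-hand side is the invariant of $X_c$. By Proposition \ref{prop:desc} and the projection formula, its right-hand side is
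\[
\sum_{G,\theta}\int_{\prod_vE^v}\delta_*j^*\widetilde\gamma\cap\prod_v\DT(X_v,\theta).
\]
Now insert \eqref{eq:g}. No signs occur, because the descendent classes have even degree.
\end{proof}

\begin{cor}\label{cor:classes}
Decompose $\Hilb^P(X_c)$ according to the orbifold Chern character $\beta=\ch(I_Z)\in H^*(IX_c)$. Every descendent invariant of a single part is a finite linear combination of invariants computed by Theorem \ref{thm:num}.
\end{cor}

\begin{proof}
Only finitely many $\beta$ occur. If $\gamma$ has degree complementary to $2k$ on a component of $IX_c$, then inserting $\tau_k(\gamma)$ multiplies the contribution of the part $\beta$ by $\int\beta\cup\gamma$. By Poincar\'e duality these numbers separate the $\beta$. Lagrange interpolation gives a polynomial in such insertions that equals one on the given part and zero on the others.
\end{proof}

\begin{rem}
Suppose that $X_0=Y_-\cup_DY_+$ is a simple degeneration and that the $\gamma_i$ extend over the total space. The simplex is an interval. We can push forward to $J\times_C\dots\times_CJ$, so $\Sigma$ need not map to $\Omega$. Fixing the type of a graph, the order of its vertices, and which of them are endpoints already gives a cone decomposition carrying a family of graphs. By moving the barycenters in Proposition \ref{prop:chart}, any given graph with an interior vertex can be kept off the rays of $\Sigma$, so its term vanishes. The remaining graphs have their vertices at the endpoints, with targets $(Y_\pm,D)$ and edge space $\Hilb(D)$. The formula then takes the form proved in \cite{Zh}: a sum over distributions of the insertions between $Y_-$ and $Y_+$, glued by the diagonal of $\Hilb(D)$. The insertions need not be disjoint from $D$.
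\end{rem}

\end{document}
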